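\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\cO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title[Calabi--Yau unions of Fano varieties]{Boundedness of Calabi--Yau unions of Fano varieties and of their smoothings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
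We study simple normal crossing varieties $V$ of dimension $n\geq 3$ with numerically trivial canonical class whose irreducible components are Fano manifolds. We show that each component meets all but at most three of the others, and that $V$ has at most $3(n+1)$ components. The bound is attained in every odd dimension, while in dimensions one and two there is no bound at all. If $H^2(\cO_V)=0$, then $V$ also carries an ample line bundle whose degree is bounded in terms of $n$. As a consequence, the Calabi--Yau manifolds of a given dimension $n\geq3$ that degenerate to such a union, with any number of components, form finitely many deformation families. The proofs use neither an ambient variety nor a smoothing of $V$.
\end{abstract}

\section{Introduction}

One of the main ways to construct Calabi--Yau manifolds is to glue simpler varieties into a variety with simple normal crossings (snc) and to smooth the result (see \cite{Fri83}, \cite{KN94}, \cite{Tyu04}, \cite{FFR21}). Bangere, Gallego and Mukherjee \cite{BGM24} propose to study the degenerations whose components are Fano manifolds. They construct and smooth many such unions with two components inside projective space.

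There are only finitely many families of Fano manifolds in each dimension, but this does not limit their unions. One might use arbitrarily many pieces, and one might glue two given pieces in infinitely many ways. The first possibility occurs for curves and surfaces. The second is how Hashimoto and Sano \cite{HS23} obtain, from blow-ups of Fano threefolds, infinitely many topological types of non-K\"ahler Calabi--Yau threefolds. Since it is open whether projective Calabi--Yau manifolds of a given dimension form finitely many families, two questions arise.
\begin{itemize}
\item[(1)] How many components can an snc union of Fano manifolds have, if its canonical class is trivial?
\item[(2)] Can the smoothings of such unions give infinitely many families of Calabi--Yau manifolds?
\end{itemize}
We answer both questions in every dimension $n\geq 3$.

\begin{theorem}[see Theorems \ref{components} and \ref{polarization}]\label{intro}
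Let $V$ be a connected projective snc variety of dimension $n\geq3$ with $\omega_V$ numerically trivial. Assume that every irreducible component of $V$ is a Fano manifold. Then:
\begin{itemize}
\item[(1)] Each component of $V$ is disjoint from at most three others.
\item[(2)] $V$ has at most $3(n+1)$ components.
\item[(3)] If $H^2(\cO_V)=0$, then $V$ has an ample line bundle $L$ with $L^n\leq c(n)$, where $c(n)$ depends only on $n$.
\end{itemize}
\end{theorem}

The bound in (1) is attained for every $n$, and the bound in (2) for every odd $n$, by smoothable varieties (Example \ref{sharp}). For instance, a Calabi--Yau threefold can break into twelve Fano threefolds in this way, but not into thirteen.

By a Calabi--Yau manifold we mean a smooth projective $n$-fold $X$ with $K_X$ numerically trivial and $H^i(\cO_X)=0$ for $0<i<n$.

\begin{corollary}[see Corollary \ref{finite}]\label{introcor}
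\textbf{Finiteness of smoothings.} For each $n\geq3$, the Calabi--Yau $n$-folds that admit a projective degeneration to a variety as in Theorem \ref{intro} form finitely many deformation families.
\end{corollary}

If $V$ were an anticanonical divisor in a Fano manifold, finiteness would follow from the boundedness of the ambient manifold. In general there is no such manifold, and we must work one component at a time. The strategy is as follows.
\begin{itemize}
\item[(a)] Inside one component, join disjoint double divisors by rational curves of anticanonical degree at most two. This shows that they are arranged as on a toric del Pezzo surface (Proposition \ref{disjoint}).
\item[(b)] Propagate this along the strata of $V$, to show that almost all components meet each other.
\item[(c)] Bound the number of double divisors on one component (Proposition \ref{valence}).
\item[(d)] Compare the two anticanonical polarizations on each double divisor, to bound the gluing maps (Proposition \ref{mixed}).
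\end{itemize}
Step (b) is the key one, and it is the step that fails for surfaces.

Let us compare this with earlier work. When $-K_V$ is ample, $V$ has at most $n+1$ components and any two of them meet \cite{Fjt14}; see also \cite{Log19}. When $V$ is the boundary of a toric Fano manifold, parts (1) and (2) of Theorem \ref{intro} are theorems of Casagrande \cite{Cas03}, \cite{Cas06}, the second being Batyrev's conjecture on Fano polytopes. Step (a) starts from her work on divisors in Fano manifolds \cite{Cas12}, and step (c) follows the plan of \cite{Cas06}, with vanishing theorems in place of convex geometry.

Boundedness is known for fibered Calabi--Yau threefolds \cite{EFGMS}, and birational boundedness for Batyrev--Borisov complete intersections \cite{BL15}. Xu \cite{Xu26} has recently bounded the Hodge numbers of all Calabi--Yau threefolds, which does not bound their deformation types. Corollary \ref{introcor} assumes no fibration and allows maximal degenerations. It does not settle the general finiteness problem, since both the Fano hypothesis and the snc hypothesis are used throughout.

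Section \ref{tools} contains steps (a) and (c). In Section \ref{count} we bound the number of components. In Section \ref{bounded} we bound the gluings and deduce finiteness. Section \ref{examples} gives examples.

\section{Main technical results}\label{tools}

We work over $\mathbb C$ and assume $n\geq3$. A \emph{Fano pair} $(Y,D)$ consists of a Fano manifold $Y$ of dimension $n$ and a reduced snc divisor $D=D_1+\dots+D_r\in|-K_Y|$. We write $P=-K_Y$. A \emph{line} is an irreducible rational curve of $P$-degree one, and a \emph{conic} is a free rational curve of $P$-degree two.

The \emph{strata} of $D$ are the connected components of the intersections of the $D_j$. The components of $D$ that do not contain a stratum $S$ cut out a divisor $\partial S$ on it, and $K_S+\partial S\sim0$. Strata of an snc variety are defined in the same way, its components being the strata of codimension zero.

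Let $V=\bigcup Y_v$ be as in Theorem \ref{intro}, and let $\partial Y_v$ be the intersection of $Y_v$ with the other components. Then $K_{Y_v}+\partial Y_v\equiv0$, so $(Y_v,\partial Y_v)$ is a Fano pair. We put $P_v=-K_{Y_v}$, and we call the components of $\partial Y_v$ \emph{double divisors}. The intersections $Y_v\cap Y_w$ may be disconnected.

\begin{lemma}\label{chains}
All minimal strata of $D$ have the same codimension $k$ in $Y$. If $k\geq2$, every stratum of codimension $k-1$ contains at most two of them, and any two of them are joined by a chain in which consecutive members lie on a common stratum of codimension $k-1$. The same holds for the strata of $V$.
\end{lemma}

\begin{proof}
Let $S$ be a stratum or $Y$ itself. By \cite[Proposition 5.1]{KK10}, $\partial S$ is empty, connected, or the disjoint union of two prime divisors. We show by induction on $\dim S$ that the minimal strata in $S$ are joined by chains in which consecutive members are divisors on a common stratum (or on $Y$). This is clear if $\partial S$ is empty or smooth. Otherwise $\partial S$ is connected, the induction hypothesis applies to its components, and two components that meet share a minimal stratum. The last argument also applies to the connected variety $V$.
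\end{proof}

\subsection{Disjoint components}
Fix a Fano pair $(Y,D)$. In this subsection, ``component'' means irreducible component of $D$.

\begin{lemma}\label{join}
Two disjoint components $A$ and $B$ are met by a common line or by a common conic.
\end{lemma}

\begin{proof}
We use \cite[Proposition 2.4 and Lemmas 2.6--2.8]{Cas12}. There is a Mori program $Y=Y_0\dashrightarrow\dots\dashrightarrow Y_m$ with extremal rays $R_0,\dots,R_m$, such that $A_i\cdot R_i>0$ for the transform $A_i$ of $A$, and $R_m$ is of fibre type. It has the following property. If $R_i$ is not in the span of the curves on $A_i$, then a general curve of $R_i$ lies in the open set where $Y_i$ is isomorphic to $Y$. This curve is a fibre of a smooth blow-up in codimension two if $i<m$, and a smooth fibre of a conic bundle if $i=m$.

Suppose that $B_i\cap A_i=\emptyset$ and $B_i\cdot R_i=0$. Every curve of $R_i$ meets $A_i$, so it is not contained in $B_i$, and hence is disjoint from $B_i$. Therefore $i<m$ and $B_{i+1}\cap A_{i+1}=\emptyset$. So there is an $i$ with $B_i\cap A_i=\emptyset$ and $B_i\cdot R_i\neq0$. This $R_i$ is not in the span of the curves on $A_i$, and its general curve is the required line or conic.
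\end{proof}

\begin{definition}
Let $A,B$ be disjoint components. A \emph{bridge} from $A$ to $B$ is a component $E$ covered by a proper irreducible family of lines $\Gamma\subset E$, finitely many through each point, such that
\[
A\cdot\Gamma=B\cdot\Gamma=1,\qquad E\cdot\Gamma=-1,\qquad X\cdot\Gamma=0\ \text{ for every other component }X.
\]
\end{definition}

\begin{remark}\label{vertical}
If a component $X\neq A,B,E$ meets the bridge $E$, then it contains every line of the family through a point of $X\cap E$. In particular $X$ meets both $A\cap E$ and $B\cap E$.
\end{remark}

\begin{lemma}\label{line}
A line $\Gamma$ that meets two disjoint components $A,B$ belongs to the family of a bridge from $A$ to $B$.
\end{lemma}

\begin{proof}
The line lies in neither $A$ nor $B$, so $A\cdot\Gamma>0$ and $B\cdot\Gamma>0$. Let $H$ be an irreducible component of the space of rational curves containing $\Gamma$. It is proper because the degree is one, and $\dim H\geq n-2$.

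Suppose that infinitely many curves of $H$ pass through one point. They sweep out a surface on which every curve is numerically proportional to $\Gamma$ \cite[II.4.21]{Kol96}. This surface meets $A$ in a curve, and that curve is disjoint from $B$, contradicting $B\cdot\Gamma>0$. So the curves of $H$ sweep out a subvariety $E$ of dimension $\dim H+1$. A covering family has degree at least two, so $E$ is a prime divisor and $\dim H=n-2$.

Every prime divisor other than $E$ has nonnegative degree on $\Gamma$. Since $D\cdot\Gamma=1$, the divisor $E$ must be a component of $D$, and so it is smooth. A general curve of $H$ is free in $E$, which gives $n-2=-K_E\cdot\Gamma+(n-1)-3$. By adjunction $E\cdot\Gamma=-1$. The equality $D\cdot\Gamma=1$ now determines the other intersection numbers.
\end{proof}

\begin{lemma}\label{conic}
Suppose that a conic meets two disjoint components $A,B$. Let $X\neq B$ be a component disjoint from $A$. Then there is a bridge from $A$ to $X$, and $X$ meets $B$. Moreover, any two such components $X$ are disjoint.
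\end{lemma}

\begin{proof}
The conic $\Gamma$ is free and $D\cdot\Gamma=2$, so $A\cdot\Gamma=B\cdot\Gamma=1$ and $X\cdot\Gamma=0$. Fix $p\in X$, and specialize $\Gamma$ to a connected cycle of rational curves through $p$. This cycle meets $X$, and it is not contained in $X$ because it meets $A$. By connectedness it has a component $\Gamma'\not\subset X$ with $X\cdot\Gamma'>0$. It then has another component $\Gamma''$ with $X\cdot\Gamma''<0$. So the cycle is a sum of two lines $\Gamma'+\Gamma''$ with $\Gamma''\subset X$, and $\Gamma'$ is its only component that meets $A$.

By Lemma \ref{line}, $\Gamma'$ belongs to a bridge from $A$ to $X$. The bridge meets $A$, so it is not $B$. Hence $B\cdot\Gamma'=0$ and $B\cdot\Gamma''=1$, and $X$ meets $B$. If a second such component $X'$ passed through $p$, the same cycle would give $X'\cdot\Gamma'>0$, contrary to the definition of a bridge.
\end{proof}

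The model for the next statement is the hexagon $A,E_1,B_1,B_0,B_2,E_2$ of lines on the del Pezzo surface of degree six.

\begin{proposition}\label{disjoint}
Let $A$ be a component, and let $\mathcal N$ be the set of components disjoint from $A$.
\begin{itemize}
\item[(1)] At most two members of $\mathcal N$ have a bridge from $A$, and at most one has none. Thus $|\mathcal N|\leq3$.
\item[(2)] Three members of $\mathcal N$ have no common point.
\item[(3)] Suppose that $\mathcal N=\{B_0,B_1,B_2\}$ has three members, with bridges $E_1,E_2$ to $B_1,B_2$. Then $E_1\cap E_2=\emptyset$ and $A$ is a bridge from $E_1$ to $E_2$. Every component $X\neq A,E_1,E_2$ that meets $A$ also meets $B_0$, $B_1$ and $B_2$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $E_1,E_2$ be bridges from $A$ to distinct $B_1,B_2\in\mathcal N$. We use Remark \ref{vertical} repeatedly. First, $E_i$ is disjoint from every member of $\mathcal N$ other than $B_i$. So $E_1\neq E_2$. Also $E_1\cap E_2=\emptyset$, since otherwise $E_1$ would meet $B_2$.

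Next, the only possible bridge from $E_1$ to $E_2$ is $A$. Indeed, let $E\neq A$ be one. It meets $E_2$, so $E\neq B_1$. It meets $E_1$, so it meets $B_1$. Applying the remark to $E$, we find that $B_1$ meets $E_2$, which is false.

(1) Suppose that $E_3$ is a bridge to a third member $B_3$. It meets $A$ but not $E_1$, so $A$ is not a bridge from $E_1$ to $E_2$. By Lemmas \ref{join} and \ref{line}, a conic meets $E_1$ and $E_2$. But $E_3$ and $B_3$ are disjoint from $E_1$ and meet each other, contradicting Lemma \ref{conic}. If a member of $\mathcal N$ has no bridge, then it is joined to $A$ by a conic, and Lemma \ref{conic} gives bridges to all the others.

(2) If $|\mathcal N|=3$, then by (1) one member $B_0$ is joined to $A$ by a conic. By Lemma \ref{conic} the other two are disjoint, and both meet $B_0$.

(3) The components $B_0$ and $B_2$ are disjoint from $E_1$ and meet each other. By Lemma \ref{conic}, no conic meets both $E_1$ and $E_2$. So there is a bridge between them, and it is $A$. It follows that $X$ meets $A\cap E_1$ and $A\cap E_2$, and hence $B_1$ and $B_2$. Finally, $A,E_1,X$ have a common point, and the first two are disjoint from $B_0$. By (2), applied to $B_0$ in place of $A$, the component $X$ meets $B_0$.
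\end{proof}

\subsection{The number of components of $D$}
For $b\in\QQ^r_{\geq0}$ write $bD=\sum b_jD_j$. Let $W$ be a union of strata. We call $b$ \emph{admissible for $W$} if $b_j=0$ whenever $D_j$ meets $W$, and some multiple of $P-bD$ has no base point on $W$.

\begin{lemma}\label{round}
Let $b$ be admissible for $W$.
\begin{itemize}
\item[(1)] For $m\geq1$, the restriction $H^0(Y,mP-\lceil mb\rceil D)\to H^0(W,mP|_W)$ is surjective.
\item[(2)] $\lceil b\rceil$ is admissible for $W$.
\end{itemize}
\end{lemma}

\begin{proof}
We use \cite[Theorem 8.1]{Fjn11}: if $\Delta\geq0$, $L$ is Cartier, $L-K_Y-\Delta$ is ample, and $W$ is a union of lc centres of $(Y,\Delta)$ disjoint from the non-lc locus, then $H^0(Y,L)\to H^0(W,L|_W)$ is surjective.

Take a small rational $\eta>0$, and let $G\sim_\QQ(1-\eta)m(P-bD)$ be obtained from a general member of a large multiple. The divisor
\[
\Delta=D+\bigl((1-\eta)mb-\lceil mb\rceil\bigr)D+G
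\]
is effective. Near $W$ it equals $D+G$, which is an snc boundary by Bertini's theorem. Since $mP-\lceil mb\rceil D-K_Y-\Delta\sim_\QQ\eta mP$, we get (1).

Choose $m$ so that $mP$ and $(m+1)P$ are base point free. By (1), the operations $b\mapsto\lceil mb\rceil/m$ and $b\mapsto\lceil(m+1)b\rceil/(m+1)$ preserve admissibility. Applying them alternately gives a nondecreasing sequence with bounded denominators, bounded above by $\lceil b\rceil$. It stabilizes at a vector in $\frac1m\ZZ^r\cap\frac1{m+1}\ZZ^r=\ZZ^r$, which must be $\lceil b\rceil$.
\end{proof}

Assume $k\geq2$, and let $Z$ be a minimal stratum. It lies on $k$ components of $D$ and is disjoint from the rest. Let $C_1,\dots,C_k$ be the strata of codimension $k-1$ that contain $Z$. Among the components disjoint from $Z$, let $N_Z$ be the sum of those that meet some $C_i$, and let $F_Z$ be the sum of the others. By Lemma \ref{chains}, each $C_i$ contains at most one minimal stratum besides $Z$. Hence $N_Z$ has at most $k$ components. The toric case of the next lemma is due to Debarre and Nill (see \cite{Cas06}).

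\begin{lemma}\label{far}
There is a $\QQ$-divisor $G_Z\sim_\QQ P$ such that $G_Z\geq N_Z+2F_Z$ and $Z\not\subset\operatorname{Supp}G_Z$.
\end{lemma}

\begin{proof}
Let $W=\bigcup C_i$, and identify divisors supported on $D$ with their coefficient vectors. A small multiple of $F_Z$ is admissible for $W$, so $F_Z$ is admissible by Lemma \ref{round}(2). By Lemma \ref{round}(1), for large $m$ the system $|m(P-F_Z)|$ defines a map $\varphi$ that is regular near $W$ and embeds $W$. At a point of $Z$, the Zariski tangent space of $W$ is that of $Y$. So $\varphi$ is unramified along $Z$.

Resolve the base locus by $\mu\colon Y'\to Y$, an isomorphism near $Z$, and let $\psi\colon Y'\to Y''$ be the Stein factorization of $\varphi\circ\mu$. By Zariski's main theorem, $\psi$ is an isomorphism over a neighbourhood of $\psi(Z)$. So the ideal sheaf $\psi_*\cO_{Y'}(-\mu^*(N_Z+F_Z))$ is trivial near $\psi(Z)$. It is globally generated after twisting by a large multiple of the hyperplane class. Hence $F_Z+\delta(N_Z+F_Z)$ is admissible for $Z$ for some $0<\delta<1$. Its round-up $N_Z+2F_Z$ is then admissible for $Z$.
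\end{proof}

\begin{lemma}\label{average}
Some real convex combination $G$ of the divisors $G_Z$ satisfies $\mult_{D_j}G\leq1$ for all $j$.
\end{lemma}

\begin{proof}
Write $lG_Z=\operatorname{div}(g_Z)$ with $g_Z\in H^0(lP)$, and $D=\operatorname{div}(f)$. Let $g$ be a general linear combination of the $g_Z$. It does not vanish identically on any stratum, so $(Y,D+\frac\varepsilon l\operatorname{div}g)$ is lc and $(Y,\frac\varepsilon l\operatorname{div}g)$ is klt for a small rational $\varepsilon>0$. For small rational $\eta>0$, put $\beta=1-\varepsilon-\eta$ and $\Delta=\beta D+\frac\varepsilon l\operatorname{div}g$. Then $(Y,\Delta)$ is klt and $-K_Y-\Delta\sim_\QQ\eta P$.

Let $\widehat Y=\operatorname{Spec}\bigoplus_mH^0(mP)$, a normal Gorenstein cone. The cone over $(Y,\Delta)$ is klt by \cite[Lemma 3.1]{Kol13}. So, if $\mathfrak a$ is the ideal generated by the $g_Z$, the multiplier ideal $\mathcal J(\widehat Y,\mathfrak a^{\varepsilon/l}f^\beta)$ is trivial. The summation formula \cite[Corollary 2]{JM08} gives
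\[
\mathcal J\bigl(\widehat Y,\mathfrak a^{\varepsilon/l}f^\beta\bigr)=\sum_{e_Z\geq0,\ \sum e_Z=1}\mathcal J\Bigl(\widehat Y,\ f^\beta\prod_Z g_Z^{\varepsilon e_Z/l}\Bigr).
\]
One summand is therefore trivial at the vertex. The cone over $D_j$ passes through the vertex, so for this summand $\beta+\varepsilon\mult_{D_j}(\sum e_ZG_Z)<1$ for every $j$. Thus all these multiplicities are less than $1+\eta/\varepsilon$. Let $\eta\to0$ and use the compactness of the simplex.
\end{proof}

\begin{proposition}\label{valence}
We have $r\leq3k$. If $r=3n$, there is a zero-dimensional stratum such that all $n$ one-dimensional strata through it have $P$-degree one.
\end{proposition}

\begin{proof}
If $k=1$, then $r=1$ because the ample divisor $D$ is connected. Let $k\geq2$. The coefficients of $N_Z+2F_Z$ add up to at least $2(r-k)-k$. With $G=\sum e_ZG_Z$ as in Lemma \ref{average}, we get
\[
2r-3k\leq\sum_j\mult_{D_j}G\leq r .
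\]
If $r=3n$, then $k=n$ and both inequalities are equalities. So $G-D$ is effective and numerically trivial, and $G=D$. For any $Z$ with $e_Z>0$ we then have $G_Z=N_Z+2F_Z$. Hence $0<P\cdot C_i=N_Z\cdot C_i\leq1$ for all $i$.
\end{proof}

\section{The components of a union of Fano varieties}\label{count}

We now pass from one component to the whole of $V$. Let $k$ be the codimension of the minimal strata of $V$. Each of them lies on $k+1$ components, and each component contains one.

\begin{theorem}\label{components}
Let $V$ be as in Theorem \ref{intro}. Then each component of $V$ is disjoint from at most three others, and $V$ has at most $3(n+1)$ components. If $k\leq2$, then $V$ has at most six components.
\end{theorem}

\begin{proof}
In Steps 1--3 we assume $k\geq3$.

\smallskip\noindent\underline{Step 1. Three components disjoint from a given $Y_v$ have no common point.}
It is enough to check this on minimal strata. Call a minimal stratum $Z$ \emph{good} if it lies on a component $Y_y$ that meets $Y_v$, where $y=v$ is allowed. We claim that a good $Z$ lies on at most two components disjoint from $Y_v$. This is clear if $y=v$. Otherwise, let $A$ be a component of $Y_y\cap Y_v$. Three such components would cut out three double divisors of $Y_y$ that contain $Z$ and are disjoint from $A$, contradicting Proposition \ref{disjoint}(2).

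Now let $Z$ be good, and let $Z'$ be a minimal stratum lying with $Z$ on a stratum of codimension $k-1$. There are $k\geq3$ components that contain both. By the claim one of them meets $Y_v$, so $Z'$ is good. By Lemma \ref{chains}, all minimal strata are good.

\smallskip\noindent\underline{Step 2. At most three components are disjoint from $Y_v$.}
Suppose that $Y_{w_1},\dots,Y_{w_4}$ are. Choose three components other than $Y_v$ through a minimal stratum of $Y_v$. By Step 1 applied to $Y_{w_i}$, each $Y_{w_i}$ meets at least two of the three. So one of them, say $Y_y$, meets at least three of the $Y_{w_i}$. Let $A$ be a component of $Y_y\cap Y_v$. By Proposition \ref{disjoint}(1), exactly three double divisors of $Y_y$ are disjoint from $A$. After renumbering, they lie on $Y_{w_1},Y_{w_2},Y_{w_3}$, and $Y_y\cap Y_{w_4}=\emptyset$.

Take $E_1,E_2\subset Y_y$ as in Proposition \ref{disjoint}(3). Since $k\geq3$, a minimal stratum in $A\cap E_1$ lies on a third double divisor $X\subset Y_y\cap Y_x$. Here $x\neq v$, and $X\neq E_2$ because $E_1\cap E_2=\emptyset$. By Proposition \ref{disjoint}(3), $Y_x$ meets $Y_{w_1},Y_{w_2},Y_{w_3}$. The components $Y_v,Y_y,Y_x$ have a common point, and the first two are disjoint from $Y_{w_4}$. By Step 1, $Y_x$ meets $Y_{w_4}$ as well. So four double divisors of $Y_x$ are disjoint from a component of $Y_x\cap Y_v$, contradicting Proposition \ref{disjoint}(1).

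\smallskip\noindent\underline{Step 3. The count.}
By Step 2 and Proposition \ref{valence}, $V$ has at most $1+3+3n$ components. Suppose that it has exactly $3n+4$. Then $k=n$. Every component has $3n$ double divisors, lying on distinct components, and is disjoint from exactly three components. The number of disjoint pairs is $3(3n+4)/2$, so $n$ is even and $n\geq4$.

Fix $v$, and let $p\in Y_v$ be the point given by Proposition \ref{valence}. By Step 1, each of the three components disjoint from $Y_v$ misses at most one of the other $n$ components through $p$. As $n\geq 4$, some $Y_y\ni p$ meets all three. By Proposition \ref{disjoint}(3), $A=Y_y\cap Y_v$ is a bridge in $Y_y$ between disjoint divisors $E_1,E_2$. Let $\Gamma\subset A$ be a line of its family through $p$.

There are $n$ double divisors of $Y_y$ through $p$. At most one of them is $E_1$ or $E_2$, and the rest contain $\Gamma$ by Remark \ref{vertical}. So $\Gamma$ is a one-dimensional stratum, and it lies on a double divisor $Y_y\cap Y_x\neq A$.

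For any component $Y_j$, let $a_j$ be the degree on $\Gamma$ of $\cO_{Y_i}(Y_i\cap Y_j)$, where $i\neq j$ and $\Gamma\subset Y_i$. This does not depend on $i$, because these line bundles agree on the intersections of the $Y_i$. For every $Y_i\supset\Gamma$ we have $P_i\cdot\Gamma=\sum_{j\neq i}a_j$. Computing in $Y_y$ gives $a_v=-1$ and $a_x=0$. Therefore
\[
P_v\cdot\Gamma=P_x\cdot\Gamma+1\geq2,
\]
contrary to the choice of $p$.

\smallskip\noindent\underline{Step 4. The case $k=2$: one component.}
Let $(Y,D)$ be a component with its double locus. By Lemma \ref{chains}, every vertex of the dual graph of $D$ has valence at most two. By the Lefschetz theorem, $D$ is connected and $H^1(D,\QQ)=0$. So the graph is a path $D_1,\dots,D_r$. A bridge from $D_1$ can only be $D_2$, and can only lead to $D_3$. By Proposition \ref{disjoint}(1) we get $r\leq4$, and if $r=4$ then $D_2$ is a bridge. By symmetry so is $D_3$.

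Let $E$ be a bridge from $A$ to $B$, and let $\gamma\subset E\cap A$ be a curve. The lines that meet $\gamma$ give a $\PP^1$-bundle $\Sigma$ over a smooth curve and a finite map $g\colon\Sigma\to E$. The divisors $s=g^*A$ and $s'=g^*B$ are disjoint sections, with $g(s)=\gamma$. The class $g^*(E+B)$ is trivial on the fibres, so it has the same degree on $s$ and $s'$. The minimal stratum $E\cap B$ meets no third component of $D$. Hence
\begin{equation}\label{signs}
g^*E\cdot s=g^*(E+B)\cdot s'=g^*P\cdot s'>0,\qquad g^*A\cdot s+g^*B\cdot s'=(s-s')^2=0.
\end{equation}
The first relation shows that $\cO(E)$ has positive degree on every curve in $E\cap A$, and likewise in $E\cap B$. These strata have dimension $n-2\geq1$. So the second relation shows that their normal bundles in $E$ cannot both have positive degree on all curves.

\smallskip\noindent\underline{Step 5. The case $k\leq2$: conclusion.}
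If $k=1$, every $\partial Y_v$ is irreducible and $V$ has two components. Let $k=2$. Form the graph whose vertices are the minimal strata of $V$ and whose edges are the double divisors that contain two of them. It is connected by Lemma \ref{chains}, and its valences are at most three.

Let $E$ be an edge and $Z$ an endpoint of valence at least two. Then $Z$ lies on a second edge $E'$, and some component $Y$ contains both $E$ and $E'$. They are interior vertices of the path of $Y$, so by Step 4 both are bridges in $Y$. In particular $N_{Z/E}=\cO_Y(E')|_Z$ has positive degree on all curves. By \eqref{signs} for the bridge $E$, this cannot happen at both endpoints of $E$.

So every edge has an endpoint of valence one, and the graph is a star with at most three edges. Its centre lies on three components, and each other vertex adds at most one more. Thus $V$ has at most six components. Each meets at least two others, and so is disjoint from at most three.
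\end{proof}

\section{Boundedness of the unions and of their smoothings}\label{bounded}

By \cite{KMM92}, Fano pairs of dimension $n$ are the fibres of finitely many smooth families with connected bases. After a base change, we may label the components of the divisor in each family. The nef cone is locally constant in a smooth family of Fano manifolds \cite{Wis09}, and it is rational polyhedral. So the nef classes in $\operatorname{Pic}Y$ form a monoid with boundedly many generators, whose intersection numbers with each other and with the $D_j$ are bounded. Here and below, ``bounded'' means bounded in terms of $n$.

It remains to control the gluing. For threefolds we use the following uniform version of the Siegel property in reduction theory.

\begin{lemma}\label{siegel}
Let $u_1,\dots,u_s$ and $u_1',\dots,u_t'$ be nef divisors on a smooth projective surface. Suppose that $s$, $t$ and all $u_\alpha\cdot u_\beta$, $u'_\alpha\cdot u'_\beta$ are at most $C$. If an ample class $h$ is a nonnegative combination of the $u_\alpha$, and also of the $u'_\beta$, then all $u_\alpha\cdot u'_\beta$ are bounded in terms of $C$.
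\end{lemma}

\begin{proof}
All implied constants depend only on $C$. Discard the numerically trivial divisors. By the Hodge index theorem, nef classes satisfy $b^2(a\cdot c)\leq2(a\cdot b)(b\cdot c)$, and two nonzero nef classes with product zero are proportional and have square zero.

Write $h=\sum x_\alpha u_\alpha$. Let $\lambda>0$ be the largest number for which $p=\sum_{x_\alpha\geq\lambda}u_\alpha$ has $p^2>0$. The $u_\alpha$ with $x_\alpha>\lambda$ are proportional and have square zero. Hence
\[
h=ce+h_0,\qquad h_0=\sum\min(x_\alpha,\lambda)\,u_\alpha,
\]
where $c\geq0$, $e$ is one of the $u_\alpha$, and $e^2=0$ if $c>0$. The class $h_0-\lambda p$ is nef, and $h_0\cdot u_\alpha=O(\lambda)$. Define $\lambda',p',c',e',h_0'$ in the same way, and assume $\lambda'\leq\lambda$. By the index inequality, it suffices to bound $p\cdot p'$.

We have $\lambda\,p\cdot p'\leq h\cdot p'=O(c'+\lambda)$. So we may assume that $c'/\lambda$ exceeds any given constant. Since $c'\leq h\cdot p=O(c+\lambda)$, the ratio $c/\lambda$ is then large as well. Now
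\[
c\,e\cdot e'+\lambda\,p\cdot e'\leq h\cdot e'=h_0'\cdot e'=O(\lambda').
\]
As intersection numbers are integers, this gives $e\cdot e'=0$ and $\lambda=O(\lambda')$. So $h_0-h_0'$ is a multiple of $e$ and has square zero. Therefore $2\lambda\lambda'\,p\cdot p'\leq2h_0\cdot h_0'=h_0^2+h_0'^2=O(\lambda\lambda')$.
\end{proof}

In higher dimension we use the next lemma. For smooth $D$ it is due to Koll\'ar (see the appendix to \cite{Bor91}).

\begin{lemma}\label{rays}
Let $(Y,D)$ be a Fano pair with $n\geq4$. A divisor on $Y$ that is nef on $D$ is nef.
\end{lemma}

\begin{proof}
We show that every extremal ray $R$ contains a curve lying in $D$. If its contraction has a fibre of dimension at least two, that fibre meets the ample divisor $D$ in a curve. Otherwise, take a rational curve in $R$ of minimal $P$-degree $\ell$. It moves in a proper family with base $H$ of dimension at least $\ell+n-3\geq\ell+1$, and the evaluation map is finite. After a finite base change, the family is the projectivization of a rank two bundle.

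The pullback of $P$ is ample and has degree $\ell$ on the fibres. So its direct image is an ample bundle of rank $\ell+1\leq\dim H$. Every section of such a bundle has a zero \cite[\S6.2 and Theorem 7.2.1]{Laz04}. A zero of the section defined by the equation of $D$ is a curve of the family contained in $D$.
\end{proof}

\begin{proposition}\label{mixed}
Let $V$ be as in Theorem \ref{intro}, and let $S\subset Y_v\cap Y_w$ be a double divisor. Then $(P_v|_S+P_w|_S)^{n-1}$ is bounded.
\end{proposition}

\begin{proof}
For $n=3$, restrict the generators of the nef monoids of $Y_v$ and $Y_w$ to $S$. Apply Lemma \ref{siegel}, with $h$ the restriction of an ample class on $V$.

Let $n\geq4$, and write $(Y,D)=(Y_v,\partial Y_v)$ and $P=P_v$. The sheaf $T^1_V$ is a line bundle on the singular locus of $V$, and its restriction to $S$ is $N_{S/Y_v}\otimes N_{S/Y_w}\otimes\cO_S(\partial S)$ \cite[\S1 and Proposition 2.3]{Fri83}. By adjunction, this restriction is $K_S+P|_S+P_w|_S$. By the Lefschetz theorem, $\operatorname{Pic}Y=H^2(Y,\ZZ)\cong H^2(D,\ZZ)$. So $c_1(T^1_V|_D)$ comes from a class $T\in\operatorname{Pic}Y$. Put $M=T+nP$. By the cone theorem, $K_S+nP|_S$ is nef for every component $S$ of $D$. So $M$ is nef on $D$, and hence on $Y$ by Lemma \ref{rays}. For every $S$, with $Y_w$ the other component through it,
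\begin{equation}\label{other}
P_w|_S\equiv(M-nP-S)|_S .
\end{equation}

Let $(Y,D)$ range over one family, and identify the Picard groups by parallel transport. By \eqref{other}, it suffices to show that only finitely many classes $M$ occur. Suppose not. The nef monoid is finitely generated, so Dickson's lemma gives distinct occurring classes $M_1,M_2,\dots$ with every $M_l-M_1$ nef. Then $(M_l-M_1)\cdot P^{n-1}\to\infty$. Since $P\sim D$, along a subsequence $(M_l-M_1)\cdot P^{n-2}\cdot S\to\infty$ for some fixed $S$.

We compute intersection numbers on the pair for which $M_1$ occurs. There $Q=(M_1-nP-S)|_S$ is ample by \eqref{other}, so
\[
(M_l-nP-S)^{n-1}\cdot S=\bigl(Q+(M_l-M_1)|_S\bigr)^{n-1}\geq Q^{n-2}\cdot(M_l-M_1)|_S\longrightarrow\infty .
\]
By \eqref{other} for $M_l$, the left side is the anticanonical degree of a component of the divisor in a Fano pair. This is bounded, a contradiction.
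\end{proof}

\begin{theorem}\label{polarization}
Let $V$ be as in Theorem \ref{intro}, with $H^2(\cO_V)=0$. Then $V$ has an ample line bundle $L$ with $L^n$ bounded.
\end{theorem}

\begin{proof}
The variety $V$ is glued from the pairs $(Y_v,\partial Y_v)$ by isomorphisms between double divisors. By Theorem \ref{components}, there are boundedly many pairs, and so finitely many combinatorial patterns of strata. By Proposition \ref{mixed}, the graph of each isomorphism has bounded anticanonical degree in $Y_v\times Y_w$. Hence the gluing data are parametrized by a scheme of finite type. The conditions that the isomorphisms match the strata in a given pattern, and are compatible on triple intersections, are constructible. After stratifying, we obtain finitely many smooth connected bases over which these conditions hold and all strata are smooth and proper.

Over each base, the glued spaces form a topologically locally trivial family. Indeed, a vector field on the base can be lifted compatibly to all strata, in order of increasing dimension, and the flows give the trivializations.

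In each family that has a projective fibre, choose one such fibre $V_0$ and an ample class in $H^2(V_0,\ZZ)$. If $V$ belongs to this family, parallel transport gives a class in $H^2(V,\ZZ)$ of the same degree. It is ample on every component, because the ample cones are locally constant. Since $H^2(\cO_V)=0$, it is the class of a line bundle $L$, which is then ample. Only finitely many degrees arise in this way.
\end{proof}

\begin{corollary}\label{finite}
Fix $n\geq3$. Consider all flat projective families $\mathcal X\to\mathbb D$ over a disc whose central fibre $V$ is as in Theorem \ref{intro} and whose other fibres $X_t$ are Calabi--Yau manifolds. Then the $X_t$ form finitely many deformation families. In particular, they have finitely many diffeomorphism types.
\end{corollary}

\begin{proof}
The fibres have Du Bois singularities, so $h^2(\cO)$ is constant in the family \cite[\S7]{KK10}. Thus $H^2(\cO_V)=0$, and Theorem \ref{polarization} gives a line bundle $L$ on $V$. After shrinking the disc, $H^2(\mathcal X,\ZZ)=H^2(V,\ZZ)$ and $H^2(\cO_{\mathcal X})=0$. So $c_1(L)$ is the class of a line bundle on $\mathcal X$. For small $t$, its restriction to $X_t$ is ample and has bounded degree. Since $K_{X_t}\equiv0$, the theorem of Koll\'ar and Matsusaka \cite{KM83} leaves finitely many Hilbert polynomials. By Matsusaka's big theorem, these fibres lie in finitely many Hilbert schemes. The remaining fibres over the punctured disc are deformations of them.
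\end{proof}

\section{Examples}\label{examples}

\begin{example}\label{sharp}
\textbf{Sharpness.} Let $S_6$ be the del Pezzo surface of degree six. For $n=2m-1$, let $V$ be the toric boundary of $S_6^m$. It has $6m=3(n+1)$ components. Each is isomorphic to the Fano manifold $\PP^1\times S_6^{m-1}$ and is disjoint from exactly three others. The variety $V$ is a hyperplane section of the anticanonical embedding of $S_6^m$, so it is smoothable in projective space to a Calabi--Yau manifold.

For $n=2m$, the toric boundary of $S_6^m\times\PP^1$ has $3n+2$ Fano components. So for even $n$ the maximum is $3n+2$ or $3n+3$, and we have not decided which.
\end{example}

\begin{example}
\textbf{The hypotheses.} The number of components becomes unbounded in each of the following situations.
\begin{itemize}
\item[(1)] $n\leq2$. Take cycles of rational curves, or the degenerations of abelian surfaces into copies of $S_6$ glued along a honeycomb.
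\item[(2)] $n=3$, with $-K_{Y_v}$ only nef and big. Mumford's construction, applied to the tiling of space by permutohedra, gives snc degenerations of abelian threefolds with arbitrarily many such components.
\item[(3)] $\omega_V$ ample. Take a union of many general hyperplanes in $\PP^{n+1}$.
\end{itemize}
\end{example}

\end{document}
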